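# Crystallization of Ginzburg–Landau vortices in the disc and the annulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the minimizers of the Ginzburg–Landau energy with boundary data $e^{id\theta}$ in a disc or an annulus, for small $\varepsilon$ and all degrees $2\le d\le\varepsilon^{-\kappa}$. Their zeros are exactly the vertices of a regular polygon. A minimizer is determined up to rotation by its number of zeros, and it has dihedral symmetry. We compute the minimal energy, and the critical degree of the annulus, up to $o(1)$. The starting point is a sharp inequality: for every $d$, the regular polygon is the only minimizer of the Bethuel–Brezis–Hélein renormalized energy in the disc.

## 1. Introduction

Let $\Omega$ be the unit disc or the annulus $\{e^{-L}<|z|<1\}$. We minimize
$$E(u)=\int_\Omega e(u),\qquad e(u)=\frac12|\nabla u|^2+\frac{(1-|u|^2)^2}{4\varepsilon^2},$$
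over $u\in H^1(\Omega;\mathbb C)$ with $u=z^d$ on the outer circle and, in the annulus, $|u|=1$ on the inner circle. Minimizers exist, satisfy $|u|\le1$, and are real analytic in $\Omega$. The problem is invariant under the rotations $R_\tau u(z)=e^{id\tau}u(e^{-i\tau}z)$ and the reflection $u\mapsto\overline{u(\bar z)}$.

### Known results

In the disc, for fixed $d$, the zeros converge along subsequences to a minimizer of the renormalized energy [BBH]
$$W(a)=-\pi\sum_{j\ne k}\ln|a_j-a_k|-\pi\sum_{j,k}\ln|1-a_j\bar a_k| .$$
The problem of finding these minimizers goes back to [BBH, Ch. XI]. Ignat, Lefter and Rădulescu [ILR] solved it for $d=2,3$, and asked whether larger $d$ gives a regular polygon or a lattice. Sandier and Soret [SS] proved that the points concentrate on the boundary as $d\to\infty$. For $E$ itself, uniqueness and symmetry are known when $d=1$; see [M, PR] for small $\varepsilon$ and [CLWY] for all $\varepsilon$. I know of no such result for $d\ge2$ and small $\varepsilon$.

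The annulus was studied by Aftalion and Rodiac [AR], motivated by experiments on superfluid rings. They found the critical degree to leading order, $|\ln\varepsilon|/2L$, and showed that above it the normalized vorticity concentrates on the outer circle. They left open whether the minimizer is unique and symmetric below this degree, and whether a giant vortex survives in the hole when $d\gg|\ln\varepsilon|$. Their results do not give the exact number or the arrangement of the vortices.

### New results

For integers $d\ge2$ and $1\le N\le d$, put $m=d-N$ and
$$w_0(a)=-\sum_{j\ne k}\ln|a_j-a_k|-\sum_{j,k}\ln|1-a_j\bar a_k|-2m\sum_j\ln|a_j|,$$
$$y_*=\frac1N\operatorname{artanh}\frac N{2d-1},$$
$$w_*(d,N)=\tfrac{2d+N-1}2\ln(2d+N-1)-\tfrac{2d-N-1}2\ln(2d-N-1)-N\ln(2N^2).$$

**Theorem 1.** *For $N$ distinct points of the open unit disc, $w_0(a)\ge w_*(d,N)$. Equality holds exactly for the regular $N$-gons centred at $0$ with radius $e^{-y_*}$. In particular, for every $d\ge2$ the minimizers of $W$ are the centred regular $d$-gons of radius $\big(\frac{d-1}{3d-1}\big)^{1/(2d)}$.*

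Let $U=F(|z|)z/|z|$ be the entire degree-one vortex for $\varepsilon=1$. Its energy in $B_R$ is $\pi\ln R+\gamma+O(R^{-2})$, which defines $\gamma$. Put
$$\Lambda=\ln\frac1\varepsilon,\qquad \Lambda'=\Lambda+\frac\gamma\pi,\qquad S(t)=\sum_{l\ge1}\frac4{l(e^{2lt}+1)}.$$
In the annulus, set $\mathcal E(0)=d^2L$ and
$$\mathcal E(N)=(d-N)^2L+N\Lambda'+w_*(d,N)-NS(NL)\qquad(1\le N\le d).$$
Throughout, $o(1)$ refers to $\varepsilon\to0$, uniformly in $d$ and in the minimizer.

**Theorem 2.** *There are $\kappa,\varepsilon_0>0$, depending only on $\Omega$, with the following property. Let $\varepsilon<\varepsilon_0$ and $2\le d\le\varepsilon^{-\kappa}$, and let $u$ be a minimizer.*

1. *The map $u$ has $N\le d$ zeros, all of degree $+1$, and $N=d$ in the disc. If $N\ge1$, they are exactly the vertices of a regular $N$-gon centred at $0$, of radius $e^{-y_*(1+o(1))}$.*
2. *Every minimizer with $N$ zeros equals $R_\tau u$ for some $\tau$. If $N\ge1$, then $R_{2\pi/N}u=u$ and, after a rotation, $u(\bar z)=\overline{u(z)}$. If $N=0$, then $u=f(|z|)e^{id\theta}$ with $f>0$.*
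3. *In the disc, $E(u)=\pi d\Lambda'+\pi w_*(d,d)+o(1)$. In the annulus,*
$$E(u)=\pi\mathcal E(N)+o(1)=\pi\min_{0\le n\le d}\mathcal E(n)+o(1).$$

**Corollary 3.** *Consider the annulus, in the same range of degrees.*

1. *Let*
$$d_c=\frac12+\frac1{2L}\Big(\Lambda'+\ln\frac\Lambda{2L}+1-S(L)\Big).$$
*Fix $\eta>0$ and let $\varepsilon$ be small. If $d\le d_c-\eta$, the minimizer is unique and equals $f(|z|)e^{id\theta}$. If $d\ge d_c+\eta$, every minimizer has zeros.*
2. *If $d/\Lambda\to\infty$, the giant vortex survives. Its degree $m=d-N$ satisfies*
$$\Big|m-\frac1{2L}\Big(\Lambda'+\ln\frac{\sqrt3}{2ed}\Big)\Big|\le\frac12+o(1).$$

The symmetry is exact at positive $\varepsilon$, while the number of vortices may be a power of $1/\varepsilon$. The exponent $\kappa$ is small. The range $\varepsilon^{-\kappa}<d\ll1/\varepsilon$, where [AR] give a weak concentration statement for $d\ll\varepsilon^{\delta-1}$, is not treated here.

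Section 2 proves Theorem 1. Sections 3–5 reduce $E$ to a point energy with an error that is a power of $\varepsilon$; expansions of this kind go back to [JS]. Section 6 shows that the zeros lie in a region where the point energy is convex. Section 7 turns this convexity into uniqueness for $E$. Symmetry then follows from uniqueness.

### Results used

Besides standard linear elliptic theory, we use the following facts.

- **(F1)** $F$ is increasing, $F'(0)>0$, $1-F(R)=O(R^{-2})$ and $F'(R)=O(R^{-3})$ [HH]. For $\varepsilon=1$, the bounded entire maps that minimize the energy under compactly supported perturbations are exactly $c$, $cU(\cdot-a)$ and $c\overline U(\cdot-a)$, with $|c|=1$ [Sh, M, Sa].
- **(F2)** A map on $B_\varrho$, $\varrho\ge\varepsilon$, with boundary values $e^{\pm in\theta}$ has energy at least $\pi n\ln(\varrho/\varepsilon)-C(n)$ [BBH, Ch. V].
- **(F3)** The bounded solutions of the equation linearized at $U$ are the real linear combinations of $iU,\partial_1U,\partial_2U$ [PR, Theorem 3.2].
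- **(F4)** Positive semidefinite matrices satisfy Oppenheim's inequality $\det(A\circ B)\ge\det A\prod_jB_{jj}$, where $\circ$ is the entrywise product. A Gram matrix of unit vectors satisfies $\det\Gamma\le1-|\Gamma_{jk}|^2$ for $j\ne k$, by the Hadamard–Fischer inequalities [HJ, §7.8].

Constants $C,c>0$ depend only on $\Omega$. Constants $C_\beta$ may also depend on the parameter $\beta$ introduced in Section 3. We write
$$z=e^{i(x+iy)},\qquad a_j=e^{i\zeta_j},\qquad \zeta_j=x_j+iy_j .$$

## 2. The polygon inequality

Since $N/(2d-1)\le2/3$, we have $1\le(2d-1)y_*\le2$. Let
$$v_j=\big((a_je^{y_*})^l\big)_{0\le l<N}\in\mathbb C^N,$$
and let $\Gamma$ be the Gram matrix of the vectors $v_j/|v_j|$.

**Lemma 2.1.** *The deficit $\mathcal D=w_0(a)-w_*$ satisfies*
$$\mathcal D\ge\sum_jV(y_j)+\max_{j\ne k}|\Gamma_{jk}|^2,\tag{2.1}$$
*where $V(y)\ge cd^2(y-y_*)^2$ for $y\le2y_*$, and $V(y)\ge c+cm(y-y_*)$ for $y\ge2y_*$.*

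*Proof.* By continuity we may assume $a_j\ne0$. Put $\Delta=\prod_{j\ne k}|a_j-a_k|$ and $\Pi=\prod_{j,k}|1-a_j\bar a_k|$. The matrices
$$A_{jk}=\sum_{0\le l<N}(a_j\bar a_k)^l,\qquad B_{jk}=\frac1{1-(a_j\bar a_k)^N}$$
are positive semidefinite. Vandermonde's formula gives $\det A=\Delta$. The product $A\circ B$ is the Cauchy matrix $\big(1/(1-a_j\bar a_k)\big)$, whose determinant is $\Delta/\Pi$. Oppenheim's inequality therefore gives
$$\prod_{j,k}|1-a_j\bar a_k|\le\prod_j(1-|a_j|^{2N}).\tag{2.2}$$
(For points of equal modulus, see also [X].) Vandermonde's formula also gives
$$\Delta=e^{-N(N-1)y_*}\det\Gamma\,\prod_j|v_j|^2 .$$
Hence
$$w_0\ge N(N-1)y_*-\ln\det\Gamma+\sum_j\Phi(y_j),$$
$$\Phi(y)=2my-\ln(1-e^{-2Ny})-\ln\sum_{0\le l<N}e^{-2l(y-y_*)}.$$
For the regular polygon of radius $e^{-y_*}$ we have $\Gamma=I$ and equality in (2.2). Direct evaluation gives $w_0=w_*$ there. Together with (F4), this proves (2.1) with $V=\Phi-\Phi(y_*)$.

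It remains to estimate $V$. Give $l\in\{0,\dots,N-1\}$ the probability weights proportional to $e^{-2l(y-y_*)}$. Then $V'=2(\mu-\nu)$, where
$$\mu=m+\mathbb E\,l,\qquad \nu=\frac N{e^{2Ny}-1},\qquad \mu(y_*)=\nu(y_*)=\frac{2d-N-1}2\ge cd .$$
We have $0\ge\mu'=-2\operatorname{Var}l\ge-2N\mu$ and $\nu'=-2\nu(N+\nu)$. Thus
$$\big(\ln(\mu/\nu)\big)'\ge2\nu>0 .$$
On $(0,2y_*]$ it follows that $\min(\mu,\nu)\ge cd$ and $|\ln(\mu/\nu)|\ge cd|y-y_*|$. So $V'$ has the sign of $y-y_*$, and $|V'|\ge cd^2|y-y_*|$ on this interval. For $y\ge2y_*$ we get $\ln(\mu/\nu)\ge c$, so $V'\ge c\mu\ge cm$. Integrating, and using $my_*\le C$, gives the bounds on $V$. ∎

*Proof of Theorem 1.* By (2.1), $\mathcal D\ge0$. Equality forces $y_j=y_*$ and $\sum_{l<N}e^{il(x_j-x_k)}=0$ for all $j\ne k$. This characterizes the regular polygon. ∎

## 3. The vortices of a minimizer

**Proposition 3.1.** *Let $0<\beta<1/10$ and $s=\varepsilon^\beta$. There is $\kappa\in(0,\beta)$ such that, for $d\le\varepsilon^{-\kappa}$ and small $\varepsilon$, every minimizer $u=\rho e^{i\varphi}$ has the following properties.*

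1. *It has $M\le1/s$ zeros $a_j$. Their mutual distances, and their distances to $\partial\Omega$, are at least $4s$.*
2. *As $\varepsilon\to0$, the maps $u(a_j+\varepsilon\,\cdot)$ subconverge in $C^2_{\rm loc}$ to $cU$ or $c\overline U$ with $|c|=1$. In particular $a_j$ has degree $n_j=\pm1$.*
3. *With $\ell(z)=\min(s,\min_j|z-a_j|)$,*
$$|\nabla\varphi|\le\frac{C_\beta}\ell,\qquad 1-\rho\le C_\beta\frac{\varepsilon^2}{\ell^2},\qquad|\nabla\rho|\le C_\beta\frac\varepsilon{\ell^2}.\tag{3.1}$$
*If $\ell=\ell(z)\ge C_\beta\varepsilon$, then $\ell\nabla\varphi(z+\ell\,\cdot)$ has $C^{1,1/2}$ norm at most $C_\beta$ on the part of $B_{1/10}$ where it is defined.*

*Proof.* Put $b=\beta/10$ and take $\kappa\le b/4$. The test map $e^{id\theta}\min(1,|z|/\varepsilon)$ gives $E(u)\le\varepsilon^{-3\kappa}$.

We use two kinds of centres $z_0$. A *boundary centre* lies on $\partial\Omega$, and then we set $T=(1-b)\Lambda$. An *interior centre* has distance at least $\varepsilon^{4b}/4$ from $\partial\Omega$, and then $T=(1-5b)\Lambda$. For $t\le T$ let
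$$\varrho=\varepsilon e^t,\qquad O_t=\Omega\cap B_\varrho(z_0),\qquad f(t)=\int_{O_t}e(u).$$
Thus $f'(t)=\varrho\int_{\Omega\cap\partial B_\varrho}e(u)$ for a.e. $t$.

**Step 1: comparison inequalities.** Suppose $t\ge t_0$, a large constant, and $f'(t)\le e^{t/2}$. The one-dimensional Sobolev inequality gives $(1-\rho)^2\le Ce^{-t}f'\le Ce^{-t/2}$ on $\Omega\cap\partial B_\varrho$. Let $n=n(t)$ be the absolute value of the degree on $\partial O_t$.

For a centre on the inner circle, first replace the trace on $\partial O_t\cap\partial\Omega$ by a unimodular map with affine phase, chosen so that $n=0$. This is admissible, because the phase is free there.

Cauchy–Schwarz gives
$$f'\ge\pi n^2(1-Ce^{-t/4})\ \text{ (interior)},\qquad f'\ge\tfrac32\pi n^2\ \text{ (boundary)}.\tag{3.2}$$
For the second bound, at the outer circle, the arc has length at most $\pi\varrho$ and the phase changes along it by $\pm2\pi n+O(d\varrho)$.

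We also have
$$f\le\pi nt+C_0f'+\varepsilon^b.\tag{3.3}$$
To see this, choose a disc of radius $\varrho/4$ well inside $O_t$, and rescale it to the unit disc. If $n=0$, use a constant there. Otherwise use $p/\max(|p|,e^{-t})$ with $p=(2z)^n-1$, or its conjugate. By conformal invariance of the Dirichlet integral, its energy is at most $\pi nt+Cn^2$. Its boundary phase has derivative at most $2n$. The rest of $O_t$ is uniformly bi-Lipschitz to a round annulus. Interpolating modulus and phase linearly there costs at most $C(f'+n^2+d^2\varrho^2)$. Minimality gives (3.3).

Interpolating instead outwards to $e^{\pm in\theta}$ on $\partial B_{2\varrho}$, and using (F2), we obtain
$$f'(t)\le B\quad\Longrightarrow\quad|f(t)-\pi nt|\le C(B).\tag{3.4}$$

**Step 2: $f(T-b\Lambda)\le C\Lambda/b$.** We may assume $f(T-b\Lambda)\ge1$. On $[T-b\Lambda,T]$, (3.2) and (3.3) give $f\le C\Lambda\sqrt{f'}+Cf'$. This also holds where $f'>e^{t/2}$, because $f\le\varepsilon^{-3\kappa}$. Hence $1\le C(\Lambda^2f^{-2}+f^{-1})f'$, and integration gives
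$$b\Lambda\le\frac{C\Lambda^2}{f(T-b\Lambda)}+3C\kappa\Lambda .$$
Fix $\kappa$ so that $3C\kappa\le b/2$.

**Step 3: a radius enclosing at most one vortex.** Let $\tau$ be a large constant. By Step 2 there is an interval $I\subset[T-2b\Lambda,T-b\Lambda]$ of length $3\tau$ with $\int_If'\le B\tau$. Here $B=C/b^2$ does not depend on $\tau$.

Call $t\in I$ good if $f'(t)\le B$. There are good times $t_1$ and $t_2$ in the first and last thirds of $I$. Since $t\to\infty$ while $f$ has bounded oscillation on $I$, (3.4) shows that $n$ is the same at all good times.

Therefore, a.e. on $I$, we have $f'\ge\vartheta\pi n^2$, with $\vartheta=0.9$ for interior centres and $\vartheta=3/2$ for boundary centres. At times that are not good this follows from $f'>B\ge f'(t_1)$. By (3.4),
$$\vartheta\pi n^2(t_2-t_1)\le\pi n(t_2-t_1)+2C(B).$$
For large $\tau$ this forces $n\le1$ at interior centres and $n=0$ at boundary centres. Thus
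$$f(t_1)\le\pi t_1+C_\beta\ \text{ (interior)},\qquad f(t_1)\le C_\beta\ \text{ (boundary)}.$$

**Step 4: the boundary.** For a.e. $t\in[\Lambda/2,t_1]$, either $f'\ge1$, or $n=0$ and (3.3) applies. In both cases $f-\varepsilon^b\le C_\beta f'$. So the energy in $\Omega\cap B(z_0,\varepsilon^{4b})$ is $o(1)$.

It follows that $\rho\to1$ uniformly within distance $\varepsilon^{4b}/2$ of $\partial\Omega$. Indeed, for such a point $z$ let $l=\min(\varepsilon,\operatorname{dist}(z,\partial\Omega))$. Interior estimates give $|\nabla u|\le C/l$ on $B_{l/2}(z)$. Moreover
$$l^{-2}\int_{B_{l/2}(z)}(1-\rho)^2=o(1).$$
This follows from the potential term if $l=\varepsilon$, and from Poincaré's inequality otherwise, since $\rho=1$ on $\partial\Omega$.

**Step 5: the interior.** By (F1), every blow-up at scale $\varepsilon$ around an interior centre is a unimodular constant or a single vortex. This proves assertion 2. It also shows that distinct zeros are at distance $\gg\varepsilon$, and that $1-\rho$ is as small as we wish where $\ell/\varepsilon$ is large.

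If $t\ge t_0$ and $f'(t)\le2\pi$, then $n\le1$ and $f\le\pi nt+C_1$, with $C_1=2\pi C_0+1$. This has two consequences.

- The function $f-\pi t$ increases wherever it exceeds $C_1$. By Step 3, $f(t)\le\pi t+C_\beta$ on $[t_0,t_1]$.
- Wherever $f>C_1$, we have $f'\ge\pi(1-Ce^{-t/4})$. If $z_0$ is a zero, then $f$ exceeds $C_1$ at a bounded time, by assertion 2. So in this case $f(t)\ge\pi t-C_\beta$.

Two zeros at distance $l\le\varepsilon^{7b}/2$ would therefore give $2\pi\ln(l/\varepsilon)\le\pi\ln(l/\varepsilon)+C_\beta$. This contradicts $l\gg\varepsilon$. Each zero carries energy at least $1$, so $M\le\varepsilon^{-3\kappa}$. Assertion 1 follows.

Next, the energy in $\Omega\cap B_{\ell(z)/2}(z)$ is at most $C_\beta$ for every $z$. Near $\partial\Omega$ this is Step 4. Within distance $\varepsilon^{8b}$ of a zero it follows from $|f-\pi t|\le C_\beta$ at that zero. At the remaining points, $n=0$ for radii below $\varepsilon^{8b}$. Then (3.3) gives $f-\varepsilon^b\le Cf'$ for radii between $\varepsilon^{9b}$ and $\varepsilon^{8b}$, so the energy at radius $\varepsilon^{9b}$ is $o(1)$.

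**Step 6: pointwise estimates.** This follows the scheme of [BBH2]. Where $\ell/\varepsilon$ is bounded, (3.1) follows from assertion 2. Elsewhere, rescale by $\ell(z)$, and put $\epsilon=\varepsilon/\ell(z)$ and $\omega=1-\rho$. Then
$$\operatorname{div}(\rho^2\nabla\varphi)=0,\qquad-\epsilon^2\Delta\omega+\rho(1+\rho)\omega=\epsilon^2\rho|\nabla\varphi|^2 .$$
On the boundary, $\omega=0$, and $\varphi$ has either zero conormal derivative or Dirichlet data with bounded derivatives (as $ds\le1$). We shrink the ball slightly at each of the following steps.

Since $\nabla\varphi$ is bounded in $L^2$ and $\rho$ is uniformly close to $1$, the $L^p$ theory bounds $\nabla\varphi$ in $L^8$. Let $k_\epsilon$ be the kernel of $(1-\epsilon^2\Delta)^{-1}$, which has mass one. The maximum principle gives
$$\omega\le\epsilon^2k_\epsilon*|\nabla\varphi|^2+Ce^{-c/\epsilon},$$
where $|\nabla\varphi|^2$ is restricted to the preceding ball. So $\epsilon^{-2}\omega$ and $\Delta\omega$ are bounded in $L^4$, and $\omega$ is bounded in $C^{1,1/2}$. Schauder estimates then bound $\nabla\varphi$ in $C^{1,1/2}$. The same comparison now gives $\omega\le C_\beta\epsilon^2$ and $|\Delta\omega|\le C_\beta$. Interpolation gives $|\nabla\omega|\le C_\beta\epsilon$. ∎

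## 4. Reduction to a point energy

From now on $r=\varepsilon^{1/50}$, and $\beta$ is a small constant depending on $\Omega$. In an expression $s^{-C}$, the exponent $C$ does not depend on $\beta$. We may therefore assume that such factors are negligible against each of the finitely many fixed powers of $\varepsilon$ used below. They absorb $M$, $d$, $\Lambda$ and $C_\beta$.

In the disc let
$$G(z,z')=-\ln|z-z'|-\ln|1-z\bar z'|$$
and $c_k=0$. In the annulus let $c_k=1-\tanh kL$ and
$$G=-\ln|z-z'|-\ln|1-z\bar z'|+L-y-y'-\sum_{k\ge1}\frac{2c_k}k\cosh ky\cosh ky'\cos k(x-x').$$
For $y>y'$, expanding the logarithms gives
$$G=L-y+\sum_{k\ge1}\frac{2\sinh k(L-y)\cosh ky'}{k\cosh kL}\cos k(x-x').\tag{4.1}$$
So in the annulus $G\ge0$ is the Green function with Neumann condition outside and Dirichlet condition inside. In both domains let $H(a)=\lim_{z\to a}(G(z,a)+\ln|z-a|)$.

A configuration $(a_j,n_j)_{j\le M}$ with $n_j=\pm1$ is *admissible* if $M\le2/s$ and all mutual and boundary distances are at least $s^3$. In the disc we also require $\sum n_j=d$. Define
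$$h=\sum_jn_jG(\cdot,a_j)-[d(L-y)],$$
$$w=\sum_{j\ne k}n_jn_kG(a_j,a_k)+\sum_jH(a_j)+\Big[d^2L-2d\sum_jn_j(L-y_j)\Big],$$
where the terms in square brackets are omitted in the disc. Put $\mathcal W=w+M\Lambda'$.

On the outer circle $\partial_\nu h=-d$, and on the inner circle $h=0$. Hence there is a unimodular map $e^{i\Theta}$ with $\nabla\Theta=-\nabla^\perp h$ that equals $z^d$ on the outer circle. It has degree $n_j$ at $a_j$. With $\Omega_r=\Omega\setminus\bigcup_j\overline B_r(a_j)$, Green's formula gives
$$\frac12\int_{\Omega_r}|\nabla\Theta|^2=\pi M\ln\frac1r+\pi w+O(s^{-C}r).\tag{4.2}$$

**Proposition 4.1.** *Let $a$ be the configuration of zeros of a minimizer $u$, and let $\chi=\varphi-\Theta$. Then*
$$|\nabla\chi|+|\nabla^2\chi|\le r^2\quad\text{on }\Omega_{r/4},\tag{4.3}$$
$$E(u)=\pi\mathcal W(a)+O(s^{-C}r),\qquad\mathcal W(a)\le\mathcal W(a')+s^{-C}r\tag{4.4}$$
*for every admissible $a'$, and*
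$$|\nabla w(a)|\le s^{-C}r^2.\tag{4.5}$$

*Proof.* The function $\chi$ is single-valued, and we normalize it to vanish on the outer circle. For every Lipschitz $\phi$ vanishing on that circle,
$$\int_\Omega\rho^2\nabla\varphi\cdot\nabla\phi=0=\int_\Omega\nabla\Theta\cdot\nabla\phi .\tag{4.6}$$
So $\int\nabla\chi\cdot\nabla\phi=\int(1-\rho^2)\nabla\varphi\cdot\nabla\phi$. The Calderón–Zygmund estimate and (3.1) give
$$\|\nabla\chi\|_{L^{4/3}}\le C\|(1-\rho^2)\nabla\varphi\|_{L^{4/3}}\le s^{-C}\varepsilon^{1/2}.$$
On balls of radius $r/40$, interpolate this with the $C^{1,1/2}$ bound of Proposition 3.1. We obtain
$$|\nabla\chi|+|\nabla^2\chi|\le s^{-C}r^{-2}(\varepsilon/r)^{1/12}=s^{-C}\varepsilon^{1/600}r^2,$$
which proves (4.3).

For an admissible $a'$, use the test map
$$e^{i\Theta'}\prod_j\min\Big(1,\frac{F(|z-a_j'|/\varepsilon)}{F(r/\varepsilon)}\Big).$$
By (4.2) and (F1), its energy is at most $\pi\mathcal W(a')+s^{-C}r$.

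Conversely, by (3.1) and (4.3), the energy of $u$ in $\Omega_r$ equals the right side of (4.2). On $\partial B_r(a_j)$, the phase of $u$ differs from $n_j\theta+\text{const}$ by $O(s^{-C}r)$, in $C^1$ as a function of $\theta$. Interpolate modulus and phase on $B_{2r}\setminus B_r$ to those of the rescaled entire vortex. This costs $\pi\ln2+O(s^{-C}r)$. Since $U$ is minimizing,
$$\int_{B_r(a_j)}e(u)\ge\pi\ln(r/\varepsilon)+\gamma-s^{-C}r .$$
This proves (4.4).

The stress tensor $T(u)=(\partial_iu\cdot\partial_ku)_{i,k}-e(u)I$ is divergence free in $\Omega$. The tensor $T(e^{i\Theta})$ is divergence free away from the $a_j$. Its flux through a small circle around $a_j$ is
$$2\pi n_j\nabla\big(h+n_j\ln|\cdot-a_j|\big)(a_j)=\pi\nabla_{a_j}w .$$
Take a cutoff $\eta_j$ equal to $1$ on $B_{s/2}(a_j)$ and supported in $B_s(a_j)$. Then
$$\pi\nabla_{a_j}w=\int\big(T(u)-T(e^{i\Theta})\big)\nabla\eta_j .\tag{4.7}$$
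Now (3.1) and (4.3) give (4.5). ∎

## 5. Signs and confinement

For $N$ points in the annulus define
$$p_k=\sum_je^{ikx_j}\cosh ky_j\quad(k\in\mathbb Z),\qquad P=\sup_{k\ge1}k^2e^{-kL/2}|p_k| .$$

**Proposition 5.1.** *All zeros of a minimizer have degree $+1$. Write $N$ for their number. In the annulus, if $N\ge1$, then*
$$y_j\le L/8,\qquad|m-\Lambda/2L|\le C\beta\Lambda,\qquad P\le C\beta m.\tag{5.1}$$

*Proof.* Let $h_j$ be the value at $a_j$ of $h+n_j\ln|\cdot-a_j|$. This function has gradient $O(s^{-2})$ on $B_s(a_j)$. So on the circle $\Sigma_j=\partial B_{s^3}(a_j)$ we have $h=h_j+O(\beta\Lambda)$, and the radial derivative of $h$ has the sign of $-n_j$. Also $\partial_\nu h<0$ on the outer circle. Hence:

$(*)$ The maximum of $h$ over $\overline{\Omega_{s^3}}$ is attained on the inner circle or on some $\Sigma_j$ with $n_j=+1$.

Deleting the point $a_j$ changes $\mathcal W$ by $-2n_jh_j+H(a_j)-\Lambda'$. For admissible configurations, $H(a_j)$ and $G(a_j,a_k)$ are $O(\beta\Lambda)$.

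*The disc.* Suppose $n_k=-1$. By $(*)$ there is $j$ with $n_j=1$ and $h_j\ge h_k-C\beta\Lambda$. Deleting both points changes $\mathcal W$ by
$$-2(h_j-h_k)-2\Lambda+O(\beta\Lambda)\le-\Lambda .$$
This contradicts (4.4).

*The annulus.* Here a single point may be deleted. Put $\lambda_\pm=(\frac12\pm C_2\beta)\Lambda/L$, with $C_2$ a large constant. By (4.4),
$$n_jh<-\lambda_-L\quad\text{on }\Sigma_j.\tag{5.2}$$
Then $(*)$ gives $h\le0$ on $\overline{\Omega_{s^3}}$, and (5.2) excludes $n_j=-1$.

Suppose $N\ge1$. Since $G\ge0$, we have $h\ge-dL$, so $d>\lambda_-$. Thus $h+\lambda_-(L-y)$ has negative normal derivative on the outer circle. It is nonpositive on the rest of $\partial\Omega_{s^3}$, and therefore in all of $\Omega_{s^3}$.

Inserting a positive vortex at a point $z$ with $|z|=1-s^3$ changes $\mathcal W$ by $2h(z)+H(z)+\Lambda'$. Since $|\nabla h|\le Cs^{-2}$ near the outer circle, (4.4) gives $h\ge-\lambda_+L$ on that circle. As $h$ is superharmonic, we conclude that
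$$-\lambda_+(L-y)\le h\le-\lambda_-(L-y)\quad\text{on }\overline{\Omega_{s^3}}.\tag{5.3}$$
Together, (5.2) and (5.3) give $y_j\le C\beta\le L/8$.

On the circle $y=L/4$, formula (4.1) now reads
$$h=-\frac{3L}4m+\sum_{k\ge1}\frac{2\sinh(3kL/4)}{k\cosh kL}\operatorname{Re}(\bar p_ke^{ikx}).$$
So (5.3) gives $\lambda_-\le m\le\lambda_+$ and $|p_k|\le C\beta\Lambda ke^{kL/4}$. ∎

For positive configurations, $w=w_0$ in the disc. In the annulus,
$$w=m^2L+w_0-\mathcal K,\qquad\mathcal K=\sum_{k\ge1}\frac{2c_k}k|p_k|^2\le CP^2 .\tag{5.4}$$
Set $\mathcal K=0$ in the disc. Comparing with the polygon of Theorem 1 in (4.4) gives
$$\mathcal D\le\mathcal K+s^{-C}r.\tag{5.5}$$

We need one more form of $w$. Put
$$g(\zeta)=-\ln|2\sin(\zeta/2)|-\operatorname{Re}\sum_{k\ge1}\frac{c_k}k\cos k\zeta .$$
In both domains, up to a constant depending on $d,N,L$,
$$w=\sum_{j\ne k}\big[g(\zeta_j-\zeta_k)+g(\zeta_j-\bar\zeta_k)\big]+\sum_j\big[g(2iy_j)+(2d-1)y_j\big].\tag{5.6}$$
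Moreover $g''>0$ on the real interval $(0,2\pi)$. This is clear in the disc. In the annulus, Poisson summation gives
$$g(x)=\sum_{k\ge1}\frac{\tanh kL}k\cos kx=-\frac L2-\sum_{n\in\mathbb Z}\ln\Big|\tanh\frac{\pi(x+2\pi n)}{4L}\Big| ,$$
and each term of the last sum, with its minus sign, has positive second derivative.

## 6. The zeros lie in a region of convexity

**Proposition 6.1.** *If a minimizer has $N\ge1$ zeros, then $y_j=y_*(1+o(1))$. If two minimizers have $N$ zeros and $\arg\prod a_j=\arg\prod a_j'$, then the zeros can be labelled and lifted so that*
$$|\zeta-\zeta'|\le C_\beta|\nabla_\zeta w(\zeta)-\nabla_\zeta w(\zeta')|.\tag{6.1}$$

*Proof.* It suffices to argue along an arbitrary sequence $\varepsilon\to0$, passing to subsequences freely. Label the points so that $x_1\le\dots\le x_N\le x_{N+1}:=x_1+2\pi$. A cyclic relabelling changes $\sum x_j$ by $2\pi$, so we can arrange $\sum x_j=\sum x_j'$.

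It is then enough to place both configurations in a convex set on which the Hessian of $w$ is uniformly positive in the directions $(\xi_j+i\eta_j)$ with $\sum\xi_j=0$.

**Step 1: bounded $d$.** By (5.1), this occurs only in the disc. Take $d$ constant. By (5.5) and (2.1), the configurations approach the optimal polygons.

Apply (2.1) to a null direction of the Hessian at such a polygon. The bound on $V$ gives $\eta=0$. The zeros of $x\mapsto\sum_{l<N}e^{ilx}$ are simple, so the term $|\Gamma_{jk}|^2$ gives $\xi_j=\xi_k$. A small convex neighbourhood of the polygon therefore has the required property.

From now on $d\to\infty$. We use the convex set
$$\mathcal U=\{x_{j+1}-x_j\ge6/N,\quad0<y_j\le0.6/d\quad\text{for all }j\}.$$

**Step 2: convexity on $\mathcal U$.** The second derivative of $g$ at $\zeta$ in the direction $v$ is $\operatorname{Re}(q(\zeta)v^2)$, where
$$q(\zeta)=\frac1{4\sin^2(\zeta/2)}+\sum_kkc_k\cos k\zeta .$$
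The function $\zeta^2q(\zeta)=1+O(\zeta^2)$ is holomorphic near $[-\pi,\pi]$ and positive on that interval.

Let $\zeta$ be $\zeta_j-\zeta_k$ or $\zeta_j-\bar\zeta_k$, reduced modulo $2\pi$ so that its real part $X_{jk}$ lies in $[-\pi,\pi]$. On $\mathcal U$ we have $|\operatorname{Im}\zeta|\le1.2/d\le|X_{jk}|/5$. Hence
$$|\arg q|\le2\arctan\tfrac15+o(1)<0.4,\qquad c\le|q|\le X_{jk}^{-2}+C .$$
Since $\cos0.4-\sin0.4>\frac12$, it follows that
$$\operatorname{Re}(qv^2)\ge|q|\big(\tfrac12(\operatorname{Re}v)^2-\tfrac32(\operatorname{Im}v)^2\big).$$
Also $\sum_{k\ne j}X_{jk}^{-2}\le\pi^2N^2/108$, and $\frac{d^2}{dy^2}g(2iy)=y^{-2}+O(1)$. By (5.6), the Hessian is at least
$$c\sum_{j,k}(\xi_j-\xi_k)^2+\Big(\frac{d^2}{0.36}-\frac{\pi^2N^2}{18}-CN\Big)\sum_j\eta_j^2 .$$
As $N\le d$, this is at least $c\sum(\xi_j^2+\eta_j^2)$ when $\sum\xi_j=0$.

**Step 3: if $\mathcal D\to0$, then $\zeta\in\mathcal U$.** By (2.1), $d|y_j-y_*|\to0$. Also
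$$dy_*\le\operatorname{artanh}\frac d{2d-1}\to\tfrac12\ln3<0.6 .$$
Next, $|\Gamma_{jk}|=\big|N^{-1}\sum_{l<N}e^{il(x_j-x_k)}\big|+o(1)$ tends to $0$ for $j\ne k$. The normalized sum has modulus at least $(\sin3)/3$ when $|x_j-x_k|\le6/N$. So $\zeta\in\mathcal U$.

By (5.5), this settles the disc. The remaining steps concern the annulus.

**Step 4: bounded $N$.** Take $N$ constant, and put $Y_j=dy_j$. Up to a constant independent of $j$, the last bracket in (5.6) equals $2Y_j-\ln Y_j+O(y_j)$. The pair terms are bounded below.

Compare with the regular polygon having $Y_j=\frac12$. This shows that the $Y_j$ stay in a compact subset of $(0,\infty)$. It also shows that at any limit point
$$2\sum_{j\ne k}g(x_j-x_k)+\sum_j(2Y_j-\ln Y_j)$$
is at most its value at that polygon. Apply Jensen's inequality to the differences $x_{j+l}-x_j$, for each $l$. It shows that the limit is equally spaced, with $Y_j=\frac12=\lim dy_*$. Thus $\zeta\in\mathcal U$.

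**Step 5: if $N\to\infty$, then $P=o(N)$.** Put $\tilde G=G+y+y'-L$. We have
$$2my-\ln(1-e^{-2y})\ge\ln m,\qquad w_*\le N\ln(d/N^2)+CN\le N\ln m+CN .$$
Separating the diagonal terms of $w_0-\mathcal K$ in (5.5) therefore gives
$$\sum_{j\ne k}\tilde G(a_j,a_k)\le CN .$$
By truncating $\tilde G$, any weak limit $\mu$ of $N^{-1}\sum\delta_{a_j}$ satisfies $\iint\tilde G\,d\mu\,d\mu\le0$.

Let $\mu_0$ be the uniform probability measure on the outer circle. By (4.1),
$$\iint\tilde G\,d\mu\,d\mu=\iint G\,d(\mu-\mu_0)\,d(\mu-\mu_0).$$
The Green energy is strictly positive definite, as one sees by reflecting across the outer circle. Hence $\mu=\mu_0$, and $p_k/N\to0$ for each $k\ge1$. Since $|p_k|\le Ne^{kL/8}$, we get $P=o(N)$.

**Step 6: if $N\to\infty$, then $P\to0$.** We use a deterministic form of the loop equations for log-gases [J].

Differentiate $w$ along $\dot\zeta_j=\cos k\zeta_j$ and along $\dot\zeta_j=\sin k\zeta_j$. Let $\dot w$ be the first derivative plus $i$ times the second. This amounts to moving all $2N$ points $\zeta_j,\bar\zeta_j$ by the field $e^{ik\zeta}$. Thus
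$$\dot p_l=ilp_{l+k},\qquad \dot y_j=ie^{ikx_j}\sinh ky_j .$$
Let $A_\alpha$ be the values of $e^{i\zeta}$ at the $2N$ points, so that $\sum_\alpha A_\alpha^l=2p_l$. The logarithmic terms of (5.6) contribute
$$-\frac i4\sum_{\alpha\ne\alpha'}(A_\alpha+A_{\alpha'})\frac{A_\alpha^k-A_{\alpha'}^k}{A_\alpha-A_{\alpha'}}=-i\Big[(2N-k)p_k+2\sum_{0<l<k}p_lp_{k-l}\Big].$$
Add the derivatives of $-\mathcal K$ and of $(2d-1)\sum y_j$. Using $p_0=N$, we find
$$i\dot w=(2N\tanh kL-k)p_k+2Q_k-(2d-1)\sum_je^{ikx_j}\sinh ky_j,\tag{6.2}$$
where
$$Q_k=\sum_{0<l<k}p_lp_{k-l}+\sum_{l\ge1}c_lp_{k+l}p_{-l}-\sum_{l\ge1,\ l\ne k}c_lp_lp_{k-l}.$$

We estimate each term. By (4.5), $|\dot w|\le o(1)e^{kL/8}$. Since $c_l\le2e^{-2lL}$, we have $|Q_k|\le CP^2k^{-2}e^{kL/2}$. Writing $\sinh=\cosh\cdot\tanh$ and comparing $\tanh ky_j$ with $\tanh ky_*$, the last term of (6.2) has modulus at most
$$2k|p_k|+2dke^{kL/8}\sum_j|y_j-y_*| .$$

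For $k\le\frac13N\tanh L$ we have $2N\tanh kL-3k\ge N\tanh L$, and we use (6.2). For larger $k$ we use $|p_k|\le Ne^{kL/8}$. The result is
$$NP\le CP^2+Cd\sum_j|y_j-y_*|+o(1).$$
Lemma 2.1 gives
$$d\sum_j|y_j-y_*|\le C\sqrt{N\mathcal D}+C\frac dm\mathcal D .$$
Moreover $\mathcal D\le CP^2+s^{-C}r$ and $d/m=1+N/m$. Therefore
$$NP\le C\Big(\frac PN+\frac1{\sqrt N}+\frac Pm\Big)NP+o(1).$$
By Step 5 and (5.1), the factor in front of $NP$ is at most $C\beta+o(1)$. This is less than $\frac12$ for small $\beta$. So $P\to0$, hence $\mathcal D\to0$, and Step 3 applies. ∎

## 7. Uniqueness

**Proposition 7.1.** *Let $u,u'$ be minimizers with the same number $N$ of zeros. If $N\ge1$, assume $\arg\prod a_j=\arg\prod a_j'$. Then $u=u'$ for small $\varepsilon$.*

The idea of proving local uniqueness through Pohozaev-type identities comes from [M, PR]. Here all estimates must be uniform in $N$.

### Differences of solutions

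Consider two solutions $\rho e^{i\varphi}$ and $\rho'e^{i\varphi'}$ that satisfy (3.1) in a region where $\ell\ge C_\beta\varepsilon$. Put
$$\psi=\varphi'-\varphi,\qquad\sigma=\rho'-\rho,\qquad\rho'^2\nabla\varphi'-\rho^2\nabla\varphi=\nabla\psi+X .$$
The field $\nabla\psi+X$ is a difference of two currents. So it is divergence free, with zero flux around each vortex. By (3.1),
$$|X|\le C_\beta\big(\varepsilon^2\ell^{-2}|\nabla\psi|+|\sigma|/\ell\big).\tag{7.1}$$
Subtracting the equations for the moduli gives
$$-\Delta\sigma+\Big(\frac{\rho^2+\rho\rho'+\rho'^2-1}{\varepsilon^2}+|\nabla\varphi'|^2\Big)\sigma=-\rho(\nabla\varphi+\nabla\varphi')\cdot\nabla\psi .$$
The coefficient of $\sigma$ is at least $\varepsilon^{-2}$. Test with $\eta^2\sigma$, where $\eta$ is a cutoff with $|\nabla\eta|\le C/\ell$. This gives
$$\int\eta^2\big(|\nabla\sigma|^2+\varepsilon^{-2}\sigma^2\big)\le C_\beta\int_{\operatorname{supp}\eta}\ell^{-2}\big(\sigma^2+\varepsilon^2|\nabla\psi|^2\big).\tag{7.2}$$
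For the pair $u,u'$, the cutoff need not vanish on $\partial\Omega$, because $\sigma=0$ there.

**Lemma 7.2.** *Apply this notation to the centred maps $u(a_j+\cdot)$ and $u'(a_j'+\cdot)$ on $B_s$. Let $A_t=\{t<|z|<2t\}$ and*
$$D(t)^2=\int_{A_t}\big(|\nabla\psi|^2+|z|^{-2}\sigma^2\big).$$
*Then, for $\varepsilon\le t\le s/2$,*
$$D(t)\le C_\beta(t/s)^{1/2}\max_{s/C_\beta\le t'\le s/2}D(t').$$

*Proof.* We argue by blow-up, in the manner of [Si]. If the claim fails, there is a sequence $\varepsilon\to0$ along which $t^{-1/2}D(t)$ attains a positive maximum on $[\varepsilon,s/2]$ at some $\bar t=o(s)$.

*Case 1: $\bar t/\varepsilon\to\infty$.* Rescale by $\bar t$, and divide $\psi,\sigma,X$ by $D(\bar t)$. By (7.2) and (7.1), $\sigma$ and $X$ tend to $0$ in $L^2_{\rm loc}(\mathbb C\setminus\{0\})$. Since $\Delta\psi=-\operatorname{div}X$, the functions $\psi$ subconverge strongly in $H^1_{\rm loc}$, modulo constants.

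The limit is harmonic on $\mathbb C\setminus\{0\}$. It satisfies $\|\nabla\psi\|_{L^2(A_t)}\le t^{1/2}$ for all $t>0$, with equality at $t=1$. But each nonconstant term of its Laurent expansion, including the logarithm, has norm proportional to an integer power of $t$. So all these terms vanish, a contradiction.

*Case 2: $\bar t/\varepsilon$ is bounded.* Rescale by $\varepsilon$, and call the two maps $v,v'$. Multiply them by unimodular constants so that $v\to U$ and $\psi$ has mean zero on $A_1$. Then also $v'\to U$. Put
$$\omega=\frac{v'-v}{D(\bar t)+\|v'-v\|_{L^2(B_1)}} .$$
These functions are bounded in $L^2_{\rm loc}$, vanish at $0$, and satisfy $|\Delta\omega|\le C|\omega|$. So they subconverge in $C^1_{\rm loc}$ to a solution $\omega$ of the equation linearized at $U$. By the normalization, $\omega\ne0$.

Write the limit as $\omega=(\sigma+iF\psi)e^{i\theta}$. Then $\omega(0)=0$, the function $\psi$ has mean zero on $A_1$, and the limiting $D$ satisfies $D(t)\le t^{1/2}$ for $t\ge1$.

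We claim that $\omega$ is bounded. The estimates (7.1) and (7.2) pass to the limit, with $\varepsilon=1$. Applying (7.2) twice, and then (7.1), gives
$$\|\sigma\|_{L^2(A_t)}=O(t^{-1/2}),\qquad\|X\|_{L^2(A_t)}=O(t^{-3/2}).$$
So $X\in L^1\cap L^2(\{|z|>1\})$. Hence $\psi_1=-\Delta^{-1}\operatorname{div}(X1_{|z|>1})$ satisfies $\psi_1\in L^4$ and $\nabla\psi_1\in L^2$.

The function $\psi-\psi_1$ is harmonic for $|z|>1$. By the growth bound it equals $\alpha_0+\alpha_1\ln|z|+O(1/|z|)$. Averaging the zero-flux condition over $A_t$ and letting $t\to\infty$ gives $\alpha_1=0$. Thus $\omega$ is uniformly bounded in $L^2$ on unit discs, and therefore bounded.

By (F3), $\omega$ is a combination of $\partial_1U,\partial_2U,iU$. The condition $\omega(0)=0$ removes the first two. The condition on the mean of $\psi$ removes the third. So $\omega=0$, a contradiction. ∎

### Proof of Proposition 7.1

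Label the zeros as in Proposition 6.1. Let $\delta=\max_j|a_j-a_j'|$, with $\delta=0$ if $N=0$. By (6.1) and (4.5),
$$\delta\le s^{-C}r^2\ll r .$$
Define $\Omega_r$ and $\ell$ using the points $a_j$. Let $\psi,\sigma,X$ now refer to the uncentred pair $u,u'$, and put
$$\phi=\chi'-\chi=\psi-(\Theta'-\Theta),\qquad Y^2=\int_{\Omega_r}\big(|\nabla\phi|^2+\ell^{-2}\sigma^2\big).$$
Let $Y_0^2$ be the same integral over $\Omega_r\setminus\Omega_{4r}$.

**Step 1: near the vortices.** For $r\le|z|\le s$, the singular parts of $\nabla\Theta'(a_j'+z)$ and $\nabla\Theta(a_j+z)$ cancel. Their difference is therefore $O(s^{-C}\delta)$. By (4.3) and (3.1), shifting $\nabla\chi'$ by $a_j'-a_j$ changes it by at most $r^2\delta$. The same shift changes $\rho'$ by at most $C_\beta\varepsilon r^{-2}\delta$.

So for $r\le t\le s/2$, the quantity $D(t)$ of Lemma 7.2 differs from the $L^2(a_j+A_t)$ norm of $(\nabla\phi,\sigma/\ell)$ by at most $s^{-C}\delta t$. Apply the lemma with $t=r$ and $t=2r$, and sum over $j$:
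$$Y_0\le s^{-C}r^{1/2}(Y+\delta).\tag{7.3}$$

**Step 2: away from the vortices.** On $\Omega_r$ we have $|\nabla\Theta'-\nabla\Theta|\le s^{-C}r^{-2}\delta$. Hence (7.2) and (7.1) give
$$\|X\|_{L^2(\Omega_{2r})}+\|\sigma/\ell\|_{L^2(\Omega_{2r})}\le s^{-C}\varepsilon r^{-3}(Y+\delta)\le r(Y+\delta).$$

Define $\hat\phi=\phi$ on $\Omega_{4r}$. On $B_{2r}(a_j)$, let $\hat\phi$ be the mean of $\phi$ over $a_j+A_{2r}$. In between, interpolate with a cutoff. Poincaré's inequality bounds the $L^2$ norm of $\nabla\hat\phi$ on these annuli by $CY_0$.

The function $\hat\phi$ vanishes on the outer circle. So (4.6), applied to $u$ and to $u'$, gives
$$\int_{\Omega_{2r}}(\nabla\phi+X)\cdot\nabla\hat\phi=0 .$$
It follows that $Y^2\le CY_0^2+Cr(Y+\delta)^2$. Combining this with (7.3) and absorbing the terms in $Y$, we obtain
$$Y\le s^{-C}r^{1/2}\delta.\tag{7.4}$$

**Step 3: balance of forces.** Write (4.7) for $u$ and for $u'$, with the same cutoff $\eta_j$, and subtract.

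Apart from the potential term, $T(u)-T(e^{i\Theta})$ is a polynomial in $(\nabla\Theta,\nabla\chi,1-\rho,\nabla\rho)$. It vanishes when the last three arguments vanish, and these are $O(r^2)$ on the support of $\nabla\eta_j$. By (3.1), the two potential terms differ by at most $C_\beta s^{-2}|\sigma|$. So the difference of the integrands is at most
$$s^{-C}\big(r^2\delta+|\nabla\phi|+|\sigma|+r^2|\nabla\sigma|\big).$$
The last factor $r^2$ appears because $T$ is quadratic in $\nabla\rho$. By (7.2), the $L^2$ norm of $\nabla\sigma$ on this support is at most $s^{-C}(Y+\delta)$. Using (7.4),
$$|\nabla w(a)-\nabla w(a')|\le s^{-C}r^{1/2}\delta .$$
By (4.5), the same bound holds in the variables $\zeta$.

Now (6.1) gives $\delta\le s^{-C}r^{1/2}\delta$, so $\delta=0$. Then $Y=0$ by (7.4). Thus $u=u'$ on $\Omega_r$, and on all of $\Omega$ by analyticity. ∎

## 8. Proofs of Theorem 2 and Corollary 3

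*Proof of Theorem 2.* Fix $\beta$ small enough for Sections 4–7, and take $\kappa$ from Proposition 3.1. By Proposition 5.1 all zeros have degree one, with $N=d$ in the disc and $N<d$ in the annulus.

If $N=0$, Proposition 7.1 shows that $u$ is the only minimizer without zeros. It is therefore invariant under all rotations and under the reflection. Hence $u=f(|z|)e^{id\theta}$ with $f$ real. Since $f$ does not vanish and $f(1)=1$, it is positive.

If $N\ge1$, the rotation $R_\tau$ adds $N\tau$ to $\arg\prod a_j$. So Proposition 7.1 gives uniqueness up to rotation, and also $R_{2\pi/N}u=u$. The $N$ zeros are nonzero and invariant under rotation by $2\pi/N$, so they form a regular polygon. Its radius is given by Proposition 6.1. After rotating so that $\prod a_j$ is real, Proposition 7.1 applied to $u$ and $\overline{u(\bar z)}$ gives the reflection symmetry.

In the disc, the energy formula follows from (4.4) and Theorem 1. In the annulus, a regular $N$-gon at height $y\le L/8$ has
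$$\mathcal K=N\sum_{l\ge1}\frac{2c_{lN}}l\cosh^2(lNy)=NS(NL)+O(y^2).$$
At any height, $\mathcal K\ge NS(NL)$. Testing (4.4) with the empty configuration and with the polygons of Theorem 1 gives $E(u)\le\pi\min\mathcal E+o(1)$. Conversely, (4.4), (5.4) and Theorem 1 give $E(u)\ge\pi\mathcal E(N)-o(1)$, because $y\to0$ when $N\ge1$. ∎

*Proof of Corollary 3.* We have
$$\mathcal E(1)-\mathcal E(0)=\Lambda'-(2d-1)L+d\ln d-(d-1)\ln(d-1)-S(L).$$
When $d\to\infty$, this equals $-(2L+o(1))(d-d_c)+o(1)$. By Theorem 2, $d\ge d_c+\eta$ therefore forces $N\ge1$.

Conversely, suppose $N\ge1$. Then $d\to\infty$ by (5.1). Drop the nonnegative pair terms $G(a_j,a_k)$ from $w$, and apply Theorem 1 to each single point. This gives
$$\mathcal W(a)-\mathcal E(0)\ge N\big(\mathcal E(1)-\mathcal E(0)-o(1)\big).$$
The left side is at most $o(1)$ by (4.4). Hence $d\ge d_c-o(1)$. Together with Theorem 2, this proves assertion 1.

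If $d/\Lambda\to\infty$, then $N\ge1$, and (5.1) gives $m\to\infty$ and $N/d\to1$. Within distance one of this value of $N$,
$$\partial_Nw_*=\tfrac12\ln\big((2d-1)^2-N^2\big)-\ln(2N^2)-1=\ln\frac{\sqrt3}{2ed}+o(1).$$
By Theorem 2,
$$-o(1)\le\mathcal E(N\pm1)-\mathcal E(N)=L\mp2Lm\pm\Big(\Lambda'+\ln\frac{\sqrt3}{2ed}\Big)+o(1).$$
These two inequalities are assertion 2. ∎
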